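\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sV}{{\mathcal V}}
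\newcommand{\bO}{{\mathbf O}}
\newcommand{\tO}{\widetilde{\mathbf O}}
\newcommand{\Og}{{\mathbf O}^{\rm gr}}
\newcommand{\rU}{{\rm U}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\ha}{\widehat{\mathfrak a}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\low}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}

\title[Minimal rational curves and Kac--Moody flag varieties]{Minimal rational curves and uniformization by Kac--Moody flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

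\begin{abstract}
A finite collection of conic bundle structures on a projective manifold, with arbitrary degenerate fibers, has a generalized Cartan matrix. When this matrix is indecomposable and symmetrizable, we construct a rational developing map from the associated Kac--Moody flag variety to the manifold, sending lines to conics. It is unique up to symmetries of the flag variety. If the conics generate the tangent bundle under Lie brackets, it is formally the quotient by a Lie algebra of vector fields. As an application, we describe isotrivial structures of varieties of minimal rational tangents (VMRT) for a large class of homogeneous fibers, including all Grassmannians, spinor varieties, Segre varieties and Veronese varieties. Such a structure need not be flat or locally homogeneous, but it is a quotient of the structure of lines on a Kac--Moody flag variety, usually of indefinite type. The obstructions that cannot be removed by restriction to rational curves are removed by a vanishing theorem for Lie algebra homology.
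\end{abstract}

\maketitle

\section{Introduction}\label{s.I}

The ground field is $\C$ and manifolds are connected. We write $V^{\vee}$ for the dual of a vector space $V$, $\BP V$ for its space of lines, and $\widehat Z\subset V$ for the cone over $Z\subset \BP V$. The enveloping algebra of a Lie algebra $\fn$ is $\rU\fn$.

\medskip
Let $X$ be a uniruled projective manifold with a family $\sK$ of minimal rational curves. The tangent directions of its members through a general point $x$ form the variety of minimal rational tangents (VMRT) $\sC_x\subset \BP T_xX$. We call the VMRT structure {\em $Z$-isotrivial} if, for general $x$, the variety $\sC_x$ in its linear span is projectively isomorphic to a fixed $Z\subset \BP V$. The following problem grew out of \cite{Hw10} and \cite{HL}; see \cite{Liu} for a recent account.

\begin{question}\label{q}
Let $Z\subset \BP V$ be the highest weight variety of an irreducible representation. What are the $Z$-isotrivial VMRT structures?
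\end{question}

The known answers compare $X$ with a homogeneous space of the same dimension. Mok \cite{Mk} and Hong--Hwang \cite{HH} recognized the rational homogeneous spaces associated with long simple roots by their VMRT's. Hwang and Li \cite{HL} related the question to the classification of irreducible holonomies \cite{MS}. Their main theorem, which is not used here, asserts local flatness when $\sC_x\subset\BP T_xX$ is a subadjoint variety other than the twisted cubic. In \cite{HL24} they gave a criterion for the existence of a torsion-free connection and deduced local symmetry for most adjoint varieties. Liu \cite{Liu} determined the exact range of this criterion: apart from the VMRT's of Hermitian symmetric spaces, subadjoint varieties and adjoint varieties, it holds for just two highest weight varieties. Outside this range there are structures that are not even locally homogeneous (\cite{HL24}, \cite{Liu}).

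We show that a homogeneous model exists far beyond this range, provided that we let it be infinite-dimensional and regard $X$ as a quotient of it. This comes from a general theorem on conic bundles.

\begin{definition}\label{d.ruling}
A {\em ruling} of a projective manifold $U$ is a surjective morphism $\pi_i:U\to U_i$ to a normal projective variety whose general fiber $C_i$ is $\BP^1$. Let $F_i\subset TU$ be the saturated subsheaf of rank 1 tangent to the fibers. It is a line bundle. Given finitely many rulings $\pi_i$, $i\in I$, with distinct $F_i$, their {\em Cartan matrix} is $A=(a_{ij})$ with $a_{ij}=\deg F_j|_{C_i}$.
\end{definition}

Rational fibrations are covered by this definition after blowing up, and $A$ does not depend on the blow-up. The matrix $A$ is a generalized Cartan matrix. For flat conic bundles this was observed by Grojnowski and Shepherd-Barron (Proposition 2.1 of \cite{GS}). When all fibers are smooth, $A$ is of finite type and $U$ is a bundle of flag varieties (\cite{OSWW}, \cite{GS}). With singular fibers, indefinite type occurs already for divisors in $\BP^2\times\BP^2$.

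Let $G/B$ be the flag ind-variety of the Kac--Moody group of $A$, with base point $o$. A fiber of its projection associated with $i\in I$ is a {\em line of type} $i$. A {\em rational map} from $G/B$, regular at $o$, is a compatible family of rational maps on the Schubert varieties, each regular at $o$. Let $\bO$ be the ring of formal functions at $o$, and $\Gamma$ the group of formal automorphisms of $(G/B,o)$ that preserve the lines of each type.

\begin{theorem}\label{t.main}
Let $U$ be a projective manifold with at least two rulings whose Cartan matrix is indecomposable and symmetrizable. Let $u\in U$ be a general point.
\begin{itemize}
\item[(1)] There is a rational map $\varphi:G/B\dashrightarrow U$, regular at $o$ with $\varphi(o)=u$, which is a development in the sense of Definition \ref{d.dev}. In particular, it sends general lines of type $i$ isomorphically to fibers of $\pi_i$.
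\item[(2)] The group $\Gamma$ acts simply transitively on the developments at $u$.
\item[(3)] The formal vector fields that preserve the lines of each type and are tangent to the fibers of $\varphi$ form a Lie algebra $\fh$, which evaluation at $o$ maps isomorphically onto $\Ker({\rm d}_o\varphi)$.
\item[(4)] Suppose that the $F_i$ generate $TU$ under Lie brackets at $u$. Then $\varphi$ is dominant and $\varphi^*\widehat{\sO}_{U,u}=\bO^{\fh}$. The pair $(A,\fh)$ determines the germ of $(U,(F_i)_{i\in I})$ at $u$ up to biholomorphism.
\end{itemize}
\end{theorem}

Symmetrizability is automatic for two rulings, and more generally when the Dynkin diagram is a tree. We call $\fh$ the {\em deck algebra}, by analogy with covering spaces. The prototype, in affine type, is the presentation of the moduli of bundles on a curve as a quotient of an affine Grassmannian (\cite{BL}, \cite{DS}). Theorem \ref{t.main} provides such a uniformization in indefinite type as well.

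\begin{definition}\label{d.class}
We consider two classes of highest weight varieties $Z\subset\BP V$ of positive dimension.
\begin{itemize}
\item[(I)] Segre products of one or more rational homogeneous spaces associated with long simple roots, each in its minimal embedding.
\item[(II)] Segre products of one Veronese variety $v_d(\BP^r)$, $d\geq 2$, with any number, possibly zero, of irreducible Hermitian symmetric spaces in their minimal embeddings.
\end{itemize}
Let $L=\Aut(Z)^0$ and let $\sum_i\lambda_i\omega_i$ be the highest weight of $V$.
\end{definition}

\begin{theorem}\label{t.vmrt}
Let $Z$ be as in Definition \ref{d.class} and let $X$ be a projective manifold with a $Z$-isotrivial VMRT structure. Then there is a symmetrizable generalized Cartan matrix $A$, obtained from that of $L$ by adding a node $0$ with $a_{i0}=-\lambda_i$, for which the following holds. Let $P\subset G$ be the maximal parabolic subgroup of the node $0$ and let $x\in X$ be general.
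\begin{itemize}
\item[(1)] There is a rational map $\psi:G/P\dashrightarrow X$, regular at $o$ with $\psi(o)=x$, which sends the images of general lines of type $0$ to members of $\sK$. Its differential maps the $L$-orbit $Z\subset \BP T_o(G/P)$ of directions of such lines isomorphically onto $\sC_x$.
\item[(2)] Suppose that the distribution spanned by the VMRT's is bracket-generating. Then $\psi$ is dominant and is formally the quotient of $G/P$ by a Lie algebra $\fh$ of vector fields preserving these lines. The pair $(A,\fh)$ determines the germ of the VMRT structure at $x$.
\item[(3)] If $X$ has Picard number $1$ and $Z$ is not linear, then $(A,\fh)$ determines $X$ among manifolds of Picard number $1$.
\end{itemize}
In class {\rm (I)} we have $a_{0i}=a_{i0}$, so that $G/P$ depends only on $Z$.
\end{theorem}

For instance, $Z={\rm Gr}(3,n)$ leads to $E_n$. When $A$ is of finite type, $\fh$ is a subalgebra of ${\rm Lie}(G)$ of dimension $\dim G/P-\dim X$. The case $\fh=0$ is the situation of \cite{Mk} and \cite{HH}. For an adjoint variety $G/P$, the case $\dim \fh=1$ is the construction of Cahen and Schwachh\"ofer \cite{CS}, whose relation to cone structures is explained in \cite{CN}. For most $Z$ the matrix is indefinite. Example \ref{e.Gr} gives classical Fano manifolds uniformized by hyperbolic Kac--Moody groups.

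We do not know whether symmetrizability can be dropped, and we do not determine which $\fh$ come from projective manifolds. In class (II), the integers $a_{0i}$ are invariants of $(X,\sK)$, and we do not claim that they depend only on $Z$.

Here is the idea of the proof. The arguments of \cite{Mk} and \cite{HL} construct a Cartan connection and kill its curvature by restricting it to compact subvarieties. No Cartan connection is available here, as the model has the wrong dimension. We therefore start from a map defined on the formal group of a free Lie algebra, which exists for trivial reasons, and correct it order by order until the Serre relations hold. The obstruction of weight $\mu=\sum\mu_j\alpha_j$ turns out to be a section of a sum of copies of $\bigotimes F_j^{-\mu_j}$. It vanishes if this line bundle is negative on some $C_i$. In finite type this always happens, but otherwise infinitely many weights remain. For exactly these weights we prove that the obstruction space is zero.

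The paper is organized as follows. Section \ref{s.van} proves a vanishing theorem in Lie algebra homology, and Section \ref{s.sym} applies it to the linearized problem. Section \ref{s.rul} extracts Serre relations from rulings. Sections \ref{s.def} and \ref{s.obs} construct formal developments, and Section \ref{s.rat} completes the proof of Theorem \ref{t.main}. Minimal rational curves are treated in Section \ref{s.vmrt}.

\section{A vanishing theorem for Kac--Moody algebras}\label{s.van}

\begin{notation}\label{n.KM}
Let $A=(a_{ij})_{i,j\in I}$ be an indecomposable symmetrizable generalized Cartan matrix with $|I|\geq 2$, and put $m_{ij}=-a_{ij}$. The Kac--Moody algebra $\fg(A)$ has Chevalley generators $e_i,f_i$, simple roots with $\alpha_j(\alpha_i^{\vee})=a_{ij}$, and an invariant form with $2(\rho,\alpha_i)=(\alpha_i,\alpha_i)>0$. Its quotient by the center is $\fg=\fn\oplus\ft\oplus\fn_+$, where $\fn$ is generated by the $f_i$. Let $Q_+=\sum {\mathbb Z}_{\geq0}\alpha_i$. We call $\mu\in Q_+$ {\em antidominant} if $\mu(\alpha_i^{\vee})\leq 0$ for all $i$. Duals, homology and cohomology of graded modules are taken weight by weight.
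\end{notation}

The goal of this section is the following.

\begin{theorem}\label{t.van}
If $\mu$ is antidominant, then $H_2(\fn_+,\fn_+)_{\mu}=0$.
\end{theorem}

We use a Bochner formula for a K\"ahler metric on the flag variety. This method is due to Teleman \cite{Te} and was developed further in \cite{FGT} and \cite{Sl}. Our metric depends on $\mu$, and we derive the formula directly.

\begin{notation}
Let $\fu$ be the real Lie algebra generated by the $e_i$. Let $*$ be the anti-involution of the split real form of $\fg(A)$ that exchanges $e_i$ and $f_i$ and fixes the Cartan subalgebra. By Theorem 11.7 and Lemma 11.6 of \cite{Kac}, the form $\langle x,y\rangle=(x,y^*)$ is positive definite on $\fu$, and
\begin{equation}\label{e.cas}
\sum_{e,e'}\langle [e,e'],x\rangle\,[e,e']=(2\rho-\alpha,\alpha)\,x\qquad (x\in\fu_{\alpha}),
\end{equation}
where $e,e'$ run over a homogeneous orthonormal basis. Write $x\low y$ for the $\fu$-component of $[x^*,y]$. The operator $x\low(\cdot)$ is adjoint to $\ad x$.

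Fix an antidominant $\mu$ and put $\nu(\alpha)=(2\rho-\mu,\alpha)$. This is positive on $Q_+\setminus\{0\}$. Let $g$ be the metric equal to $\nu(\alpha)\langle\, ,\rangle$ on $\fu_{\alpha}$, extended to tensors, and let $\dagger$ denote adjoints for $g$. Define
$$N_xy=x\circ y=\frac{\nu(\beta)}{\nu(\alpha+\beta)}[x,y]\qquad(x\in\fu_{\alpha},\ y\in\fu_{\beta}).$$
Then $N$ is a representation isomorphic to the adjoint one, and
$$x\circ y-y\circ x=[x,y],\qquad N_x^{\dagger}y=x\low y.$$
Operators on $\fu$ act on tensors as derivations.

Take $x,y,z,w\in\fu$ of weights $\alpha,\beta,\gamma,\delta$ with $\alpha+\beta=\gamma+\delta$, and let $a,b,c,d$ be the values of $\nu$ on these weights. Put
$$s=a+b,\qquad \Omega=([x,z^*],[y,w^*]),\qquad \Omega'=([x,w^*],[y,z^*]).$$
Define a self-adjoint, weight-preserving operator $K$ on $\fu\otimes\fu$ by
\begin{equation}\label{e.K}
s\cdot g(K(x\otimes y),z\otimes w)=\min(a,c)\min(b,d)\,\Omega+\min(a,d)\min(b,c)\,\Omega'.
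\end{equation}
The right-hand side is symmetric in $z,w$. Thus $K$ takes values in symmetric tensors and kills alternating tensors.
\end{notation}

\begin{lemma}\label{l.boch}
Let $\partial$ be the boundary operator of $\wedge^{\bullet}\fu\otimes\fu$ for the representation $N$. On $(\wedge^2\fu\otimes\fu)_{\mu}\subset\fu^{\otimes3}$ we have
$$\square:=\partial\partial^{\dagger}+\partial^{\dagger}\partial=\sum_vN_vN_v^{\dagger}+2+K_{13}+K_{23},$$
where $v$ runs over a homogeneous $g$-orthonormal basis of $\fu$.
\end{lemma}

\begin{proof}
Let $\epsilon(x)$ be exterior multiplication and $\iota(x)$ its adjoint. Up to sign, $\partial=\sum N_v\iota(v)$ and $\partial^{\dagger}=\sum\epsilon(v)N_v^{\dagger}$. All sums below are finite on each weight space. From $[N_v,\epsilon(v')]=\epsilon(v\circ v')$ and $[\iota(v),N_{v'}^{\dagger}]=\iota(v'\circ v)$ we obtain
$$\square=\sum_vN_vN_v^{\dagger}+\sum_{v,v'}\epsilon(v')\Theta(v,v')\iota(v)-\sum_{v,v'}\epsilon(v\circ v')\iota(v'\circ v),$$
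where $\Theta(x,z)=[N_z^{\dagger},N_x]-N_{z\low x}-N^{\dagger}_{x\low z}$. By (\ref{e.cas}), the last term, with its sign, is the derivation of $\wedge^{\bullet}\fu$ that acts on $\fu_{\alpha}$ by $(2\rho-\alpha,\alpha)/\nu(\alpha)$.

The Jacobi identity gives $\langle[x,y],[z,w]\rangle=\Omega'-\Omega$. Evaluating term by term, we find
\begin{align*}
g(\Theta(x,z)y,w)&=g(x\circ y,z\circ w)-g(z\low y,x\low w)\\
&\qquad-g((z\low x)\circ y,w)-g(y,(x\low z)\circ w)\\
&=\frac{bd}{s}(\Omega'-\Omega)-\max(b-c,0)\,\Omega'+{\bf 1}_{a>c}\,b\,\Omega+{\bf 1}_{a<c}\,d\,\Omega.
\end{align*}
If $a=c$, then $\alpha-\gamma$ is not a root, so $\Omega=(\alpha,\beta)\langle x,z\rangle\langle y,w\rangle$. Comparison with (\ref{e.K}) gives in all cases
$$g(\Theta(x,z)y,w)=g(K(x\otimes y),z\otimes w)-\frac{(\alpha,\beta)}{\nu(\alpha)}\,g(x,z)\,g(y,w).$$
The operator $K$ contributes nothing between the two exterior factors. On a tensor with weights $\beta_1+\beta_2+\beta_3=\mu$, the scalar terms add up to
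$$\sum_{p=1}^{2}\frac{(2\rho-\beta_p,\beta_p)-(\beta_p,\mu-\beta_p)}{\nu(\beta_p)}=2.\qedhere$$
\end{proof}

\begin{lemma}\label{l.K}
For a symmetric tensor $\chi\in\fu\otimes\fu$ of weight $\eta$, we have
$$\nu(\eta)\,g(K\chi,\chi)=2\sum_e g(N_e^{\dagger}\chi,N_e^{\dagger}\chi)-(2\rho-\eta,\eta)\,g(\chi,\chi),$$
where $e$ runs over a homogeneous basis orthonormal for $\langle\, ,\rangle$.
\end{lemma}

\begin{proof}
The two terms of (\ref{e.K}) contribute equally on symmetric tensors. So the left-hand side is obtained by summing $2\min(a,c)\min(b,d)\,\Omega$ over pairs of terms $x\otimes y$, $z\otimes w$ of $\chi$.

Expand $N_e^{\dagger}(x\otimes y)=(e\low x)\otimes y+x\otimes(e\low y)$. We have
$$\sum_e g(e\low x,z)\,g(y,e\low w)={\bf 1}_{a>c}\,cb\,\Omega,$$
and the other cross term is ${\bf 1}_{a<c}\,ad\,\Omega$. Hence the cross terms on the right-hand side equal the terms with $a\neq c$ on the left-hand side. Symmetrizing in $e,e'$ and using (\ref{e.cas}), we get
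$$2\sum_e g(e\low x,e\low z)=2\sum_{e,e'}g(e',e')\langle x,[e,e']\rangle\langle z,[e,e']\rangle=(2\rho-\alpha,\alpha)\,g(x,z).$$
So the remaining terms on the right-hand side are $g(x,z)g(y,w)$ times
$$(2\rho-\alpha,\alpha)+(2\rho-\beta,\beta)-(2\rho-\eta,\eta)=2(\alpha,\beta).$$
These are the terms with $a=c$ on the left-hand side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.van}]
Suppose $\mu=\eta+\gamma$ with $\eta\in Q_+$ and $\gamma$ a positive root. We claim that $(\gamma,\eta)\leq0$. If $\gamma$ is real, this follows from $(\gamma,\mu)\leq0<(\gamma,\gamma)$. If $\gamma$ is imaginary, choose $w$ in the Weyl group with $w\gamma$ antidominant. An antidominant element is the smallest in its orbit, so $w\eta=(w\mu-\mu)+\eta+(\gamma-w\gamma)\in Q_+$. Thus $(w\gamma,w\eta)\leq0$, as claimed.

It follows that $(2\rho-\eta,\eta)=\nu(\eta)+(\gamma,\eta)\leq\nu(\eta)$. By Lemma \ref{l.K}, we have $K_{p3}\geq-\frac12(1+\Pi_{p3})$ on $(\fu^{\otimes3})_{\mu}$, where $\Pi_{p3}$ transposes the indicated factors. The eigenvalues of $\Pi_{13}+\Pi_{23}$ on $\wedge^2\fu\otimes\fu$ are $1$ and $-2$. Lemma \ref{l.boch} now gives $\square\geq2-\frac32>0$.
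\end{proof}

\section{Symmetries of the flag variety}\label{s.sym}

\begin{notation}\label{n.O}
Let $\ff$ be the free Lie algebra on the $f_i$. Whenever a pair $i\neq j$ is fixed, we write
$$m=m_{ij},\qquad\theta_k=(\ad f_i)^kf_j,\qquad\sigma_{ij}=\theta_{m+1}.$$
By the Gabber--Kac theorem (Theorem 9.11 of \cite{Kac}), $\fn$ is the quotient of $\ff$ by the ideal generated by the $\sigma_{ij}$. The elements $f_i,\theta_0,\dots,\theta_m$ remain linearly independent in $\fn$. Let $\Sigma_{ij}$ be their span.

The rings of functions on the formal groups of $\fn$ and $\ff$ are
$$\bO=\Hom(\rU\fn,\C)=\prod_{\mu\in Q_+}\bO_{\mu}\quad\subset\quad\tO=\Hom(\rU\ff,\C).$$
Put $\Og=\bigoplus\bO_{\mu}$ and $h(o)=h(1)$. A superscript $(l)$ denotes the part of height $l$ of a graded object. For $x\in\ff$, the left-invariant derivation $(xh)(w)=h(wx)$ acts on both rings. For $x\in\fn$, the right-invariant derivation $(R_xh)(w)=-h(xw)$ acts on $\bO$ and commutes with the left-invariant ones. For either action, $\Og$ is dual to a free $\rU\fn$-module, so it has no higher cohomology.
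\end{notation}

\begin{definition}\label{d.a}
Let $\fa_{\mu}$ be the space of continuous derivations $s$ of $\bO$ of weight $\mu$ such that $[f_i,s]=\beta_i(s)f_i$ for some $\beta_i(s)\in\bO$ and all $i$. Put $\fa=\bigoplus\fa_{\mu}$.
\end{definition}

We can identify $\bO$ with the space of functionals on $\rU\fg$ vanishing on the left ideal generated by $\ft\oplus\fn_+$. This is the ring of formal functions on $G/B$ at $o$, and $R$ extends to an action of $\fg$ on it. The subring $\Ker f_i$ is obtained in the same way from the minimal parabolic subalgebra containing $f_i$, so it is $\fg$-stable. A continuous derivation killing $\Ker f_i$ is a multiple of $f_i$. Hence $\fg$ maps to $\fa$, injectively by Proposition 1.7 of \cite{Kac}. From now on $\fg\subset\fa$, with $x\in\fn$ identified with $R_x$.

\begin{definition}\label{d.Delta}
Let $M=\bigoplus_{i\neq j}\Og\otimes\Sigma_{ij}$. The weight of $h\otimes s$ in the summand $(i,j)$ is defined to be ${\rm wt}(h)+{\rm wt}(s)-{\rm wt}(\sigma_{ij})$. For $b=(b_i)_{i\in I}\in\tO^I$ and $i\neq j$, put $\delta_0=0$ and
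\begin{equation}\label{e.delta}
\delta_{k+1}=[f_i,\delta_k]+(k\,f_ib_i+f_ib_j)\,\theta_k-(\theta_kb_i)\,f_i\qquad(0\leq k\leq m).
\end{equation}
The elements $\delta_{m+1}\in\tO\otimes\Sigma_{ij}$ are the components of $\Delta(b)$. Unless stated otherwise, we regard $\Delta$ as a map $(\Og)^I\to M$. It preserves weights and commutes with the action of $\fn$ by $R$ on $\Og$.
\end{definition}

The main result of this section is the following.

\begin{theorem}\label{t.lin}
The sequence of $\fn$-modules
$$0\longrightarrow\fn\longrightarrow\fa\stackrel{\beta}{\longrightarrow}(\Og)^I\stackrel{\Delta}{\longrightarrow}M$$
is exact, and the space of invariants $(\Coker\Delta)^{\fn}$ has no antidominant weight.
\end{theorem}

\begin{proof}
The derivations of $\bO$ of weight $\mu$ form the space $\prod_{\gamma}\bO_{\mu+\gamma}\otimes R(\fn_{-\gamma})$. Bracketing with left-invariant derivations acts only on the first factor. Thus, for this action, the invariant derivations are the $R_x$, and the first cohomology of $\fn$ vanishes. In particular $\Ker\beta=\fn$.

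Given $b\in(\Og)^I$, let $\zeta$ be the 1-cocycle of $\ff$ with values in derivations of $\bO$ such that $\zeta(f_i)=b_if_i$. Induction on $k$ shows that $\zeta(\theta_k)=(kb_i+b_j)\theta_k+\delta_k$. So $\zeta(\sigma_{ij})=\delta_{m+1}$, and $\Delta(b)=0$ if and only if $\zeta$ descends to $\fn$. This happens if and only if $\zeta=[\,\cdot\,,s]$ for some $s$, that is, $b=\beta(s)$. This proves exactness.

Next we show that the $\fg$-module $\fa/\fg$ is integrable. Its weights lie in $Q_+\setminus\{0\}$ and have finite multiplicities, so the $f_i$ act locally nilpotently. The coefficients of $\theta_0$ and $\theta_m$ in $\delta_{m+1}$ are
$$f_i^{m+1}b_j\qquad\mbox{and}\qquad(m+1)\,f_i\bigl(b_j+\tfrac m2b_i\bigr).$$
Each $i$ has some $j$ with $m_{ij}>0$. Hence there is an integer $n_0$ with $f_i^{n_0}b_j=0$ for all $b\in\Ker\Delta$ and all $i,j$, including $i=j$. For fixed $\mu$ and large $n$, we have $(\rU\fn)_{-\mu-n\alpha_i}\subset(\rU\fn)f_i^{n_0}$, as we see by moving the letters $f_i$ to the right with the Serre relations. So $\fa_{\mu+n\alpha_i}=0$ for large $n$, and $e_i$ acts locally nilpotently.

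By complete reducibility (Theorem 10.7 of \cite{Kac}), $\fa/\fg$ is a direct sum of duals of integrable highest weight modules $L(\Lambda)$. By the theorem of Garland and Lepowsky \cite{GL}, the weights of $H^2(\fn,L(\Lambda)^{\vee})$ are $\rho-w(\Lambda+\rho)$ with $w$ of length 2. None of these is antidominant. The $\fn$-module $\fa/\fn$ has a filtration whose quotients are the trivial module $\ft$, the module $\fg/(\fn\oplus\ft)\cong\fn^{\vee}$, and $\fa/\fg$. Since $H^2(\fn,\fn^{\vee})_{\mu}$ is dual to $H_2(\fn_+,\fn_+)_{\mu}$, Theorem \ref{t.van} shows that $H^2(\fn,\fa/\fn)$ has no antidominant weight.

Finally, we have an exact sequence
$$M^{\fn}\longrightarrow(\Coker\Delta)^{\fn}\longrightarrow H^1(\fn,{\rm Im}\,\Delta)\cong H^2(\fn,\fa/\fn).$$
The weights of $M^{\fn}=\bigoplus1\otimes\Sigma_{ij}$ are positive multiples of simple roots and the weights $m_{ij}\alpha_i+\alpha_j$. None of these is antidominant either.
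\end{proof}

\begin{notation}
Put $\ha_+=\prod_{\mu\in Q_+\setminus\{0\}}\fa_{\mu}$ and $\ha=\fn\oplus\ft\oplus\ha_+$. This is the Lie algebra of formal vector fields meant in Theorem \ref{t.main}. Let the torus $T=(\C^{\times})^I$ act on $\bO$ through the grading, and put $\Gamma=T\ltimes\exp(\ha_+)$. Remark \ref{r.Gamma} shows that this is the group described in Section \ref{s.I}.
\end{notation}

\begin{remark}
In finite type $\fa=\fg$, because the lowest weights of $\fa/\fg$ would be nonzero and antidominant. In general $\fa$ is larger. For example, if $m_{ij},m_{ji}\geq2$, then (\ref{e.delta}) gives $\dim\fa_{\alpha_i+\alpha_j}=2$.
\end{remark}

\section{Rulings and their Serre relations}\label{s.rul}

Let $\pi_i:U\to U_i$, $i\in I$, be as in Definition \ref{d.ruling}. We write $\xi_i$ for a local generator of $F_i$. The {\em smooth locus} of $\pi_i$ is the preimage of the largest smooth open subset of $U_i$ over which $\pi_i$ is a smooth $\BP^1$-fibration.

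We use two simple facts. First, a general fiber $C_i$ avoids any given closed subset of codimension at least 2. Second, a prime divisor $Y\subset U$ that does not dominate $U_i$ is tangent to $F_i$, since it is a component of the divisor of a rational function killed by $\xi_i$. Consequently, {\em for every nonzero rational function $h$, the function $\xi_i(h)/h$ is regular at the generic point of such a divisor $Y$}.

\begin{lemma}\label{l.GCM}
The Cartan matrix of a collection of rulings is a generalized Cartan matrix.
\end{lemma}

\begin{proof}
Clearly $a_{ii}=2$. For $j\neq i$, the line bundle $F_j$ maps nontrivially to the trivial normal bundle of $C_i$, so $a_{ij}\leq0$. Suppose $a_{ij}=0$. Then this map vanishes nowhere and has constant image. Hence $F_i$ and $F_j$ are independent along $C_i$ and span a foliation. It follows that the image of $F_i$ in the normal bundle of $C_j$ lies in a constant line. If $a_{ji}<0$, then $F_i$ and $F_j$ coincide along a prime divisor $Y$ dominating $U_j$. This divisor misses $C_i$, so it is tangent to $F_i$, and thus to $F_j$. That is impossible, because $Y\to U_j$ is generically \'etale.
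\end{proof}

The next proposition says that along the fibers of $\pi_i$, the bundle $F_j$ satisfies a canonical differential equation of order $m_{ij}+1$, which has no poles along divisors of degenerate fibers.

\begin{proposition}\label{p.J}
There is a Zariski open subset $U^o\subset U$, with complement of codimension at least $2$, on which the $F_i$ are subbundles of $TU$ and the following holds. For $i\neq j$ there are a vector bundle $J_{ij}$ with a partial connection $\nabla$ along $F_i$, and a factorization $F_j\to J_{ij}\to TU/F_i$ of the natural map, such that
\begin{itemize}
\item[(1)] the second arrow carries $\nabla_{\xi_i}$ to $[\xi_i,\cdot\,]$;
\item[(2)] the sections $\nabla_{\xi_i}^k\xi_j$, $0\leq k\leq m$, form a local frame of $J_{ij}$;
\item[(3)] on the smooth locus of $\pi_i$, we have $J_{ij}=\pi_i^*(\pi_{i*}F_j^{\vee})^{\vee}$ with its natural connection, and $F_j\to J_{ij}$ is dual to evaluation.
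\end{itemize}
\end{proposition}

\begin{proof}
On the smooth locus, take (3) as the definition. There $TU/F_i=\pi_i^*TU_i$, and the second arrow is dual to the pull-back of $T^{\vee}U_i\to\pi_{i*}F_j^{\vee}$. So (1) holds. Since the sections of $\sO_{\BP^1}(m)$ generate $m$-jets, (2) holds too. Therefore
$$\nabla_{\xi_i}^{m+1}\xi_j=\sum_{k=0}^mc_k\nabla_{\xi_i}^k\xi_j$$
for some rational functions $c_k$.

Let $s_0,\dots,s_m$ be a basis of $\pi_{i*}F_j^{\vee}$ at the generic point of $U_i$. The rational functions $s_l(\xi_j)$ form a fundamental system of solutions of the operator $\xi_i^{m+1}-\sum c_k\xi_i^k$. This operator is therefore a product of operators $\xi_i-\xi_i(h)/h$, where the $h$ are ratios of successive Wronskians. Hence the $c_k$ are regular at the generic point of every prime divisor outside the smooth locus. It follows that, off a subset of codimension at least 2, the frames in (2) define an extension of $J_{ij}$ that is stable under $\nabla$. It is independent of the $\xi$'s, being generated by $F_j$ under $\nabla$. The second arrow extends because it sends $\nabla_{\xi_i}^k\xi_j$ to the class of $(\ad\xi_i)^k\xi_j$.
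\end{proof}

\begin{notation}\label{n.S}
On $U^o$, let $S_{ij}$ be the fiber product of $J_{ij}$ and $TU$ over $TU/F_i$. It contains $F_i$ and has the sections $\eta_k=(\nabla_{\xi_i}^k\xi_j,(\ad\xi_i)^k\xi_j)$. A local frame is $\xi_i,\eta_0,\dots,\eta_m$, so there are regular functions $c,c_k$ with
\begin{equation}\label{e.serre}
\eta_{m+1}=c\,\xi_i+\sum_{k=0}^mc_k\eta_k.
\end{equation}
\end{notation}

From now until the end of Section \ref{s.rat}, the Cartan matrix is assumed to be as in Notation \ref{n.KM}.

\begin{definition}\label{d.dev}
Let $u\in U^o$ lie in the smooth locus of every $\pi_i$. A {\em development} at $u$ is a local homomorphism $\varphi^*:\sO_{U,u}\to\bO$ with the following properties.
\begin{itemize}
\item[(D1)] There are units $t_i\in\bO$ such that $f_i\varphi^*g=t_i\,\varphi^*(\xi_ig)$ for all $g\in\sO_{U,u}$ and all $i$.
\item[(D2)] We have $f_i^{m_{ij}+1}\bigl(t_j\,\varphi^*(s(\xi_j))\bigr)=0$ for $i\neq j$ and all $s$ in the stalk of $\pi_{i*}F_j^{\vee}$ at $\pi_i(u)$.
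\end{itemize}
\end{definition}

Neither condition depends on the choice of the $\xi_i$. Condition (D1) says that ${\rm d}\varphi(f_i)=t_i\xi_i$. Condition (D2) says that sections of $F_j^{\vee}$ on complete fibers of $\pi_i$ pull back to sections on complete lines of type $i$.

\section{The defect of a free development}\label{s.def}

If $\bO$ is replaced by $\tO$, then (D1) can be solved for arbitrary $t_i$.

\begin{lemma}\label{l.free}
Let $\sA$ be a commutative algebra with derivations $\xi_i$ and a homomorphism $\chi:\sA\to\C$, and let $t_i\in\tO$. There is a unique homomorphism $\varphi^*:\sA\to\tO$ with $(\varphi^*g)(o)=\chi(g)$ and $f_i\varphi^*g=t_i\varphi^*(\xi_ig)$. It satisfies
\begin{equation}\label{e.tri}
(\varphi^*g)(f_{i_1}\cdots f_{i_r})=t_{i_1}(o)\cdots t_{i_r}(o)\,\chi(\xi_{i_1}\cdots\xi_{i_r}g)+\cdots,
\end{equation}
where the dots stand for a linear combination, with coefficients depending only on the $t_i$, of the values of $\chi$ on derivatives of $g$ of order less than $r$.
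\end{lemma}

\begin{proof}
The Leibniz rule gives (\ref{e.tri}), and hence uniqueness. For existence, let $f_i$ act on $\tO\otimes\sA$ by $f_i\otimes1+t_i\otimes\xi_i$. Send $y\in\tO\otimes\sA$ to the functional whose value on $w\in\rU\ff$ is the value of $wy$ at $(o,\chi)$. This is an $\ff$-equivariant algebra homomorphism to $\tO$, equal to the identity on $\tO$. Its restriction to $\sA$ is $\varphi^*$.
\end{proof}

\begin{setup}\label{setup}
Fix an affine open subset $W\subset U^o$ and generators $\xi_i$ of the $F_i$ on $W$. A {\em free development} is a homomorphism $\varphi^*:\sO_{U,u}\to\tO$, $u\in W$, given by Lemma \ref{l.free} for some units $t_i$. Write
$$t_i=\tau_i\exp(b_i),\qquad\tau_i\in\C^{\times},\quad b_i(o)=0.$$
Thus free developments correspond to triples $(u,\tau,b)$. These are the points of the algebra $\widetilde{\sJ}$ generated over $\sO(W)$ by $\tau_i^{\pm1}$ and the coordinates $b_i[w]=b_i(w)$, which depend linearly on $w$ in the augmentation ideal of $\rU\ff$. Give $\tau_i$ degree $\alpha_i$ and $b_i[w]$ degree $-{\rm wt}(w)$. The derivations
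$$D_jg=\tau_j\,\xi_jg\quad(g\in\sO(W)),\qquad D_j\tau_i=\tau_i\,b_i[f_j],\qquad D_j\,b_i[w]=b_i[f_jw]$$
define an action $w\mapsto D_w$ of $\rU\ff$ on $\widetilde{\sJ}$. At a point $\varphi$, the {\em Taylor series} of $y\in\widetilde{\sJ}$ is the element $w\mapsto(D_wy)(\varphi)$ of $\tO$. Taking Taylor series is an $\ff$-equivariant homomorphism. It sends $\tau_i$ to $t_i$ and $g$ to $\varphi^*g$.
\end{setup}

\begin{definition}\label{d.defect}
Let $\sT_{ij}$ be the free $\tO$-module of derivations with basis $f_i,\theta_0,\dots,\theta_{m+1}$. For a free development $\varphi$, define an $\tO$-linear map $\Phi:\sT_{ij}\to\varphi^*S_{ij}$ by
$$\Phi(f_i)=t_i\xi_i,\qquad\Phi(\theta_k)=\bigl(\nabla_{f_i}^k(t_j\xi_j),\,{\rm d}\varphi(\theta_k)\bigr),$$
using the pulled-back connection. By the usual formula for ${\rm d}\varphi$ of a bracket, the two components agree in $\varphi^*(TU/F_i)$, and
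\begin{equation}\label{e.rec}
\Phi(\theta_0)=t_j\eta_0,\qquad\Phi(\theta_{k+1})=f_i\cdot\Phi(\theta_k)-(\theta_kt_i)\,\xi_i.
\end{equation}
Here $f_i\cdot(h\xi_i)=(f_ih)\xi_i$ and $f_i\cdot(h\eta_l)=(f_ih)\eta_l+ht_i\eta_{l+1}$. Hence $\Phi$ maps $\tO\otimes\Sigma_{ij}$ isomorphically onto $\varphi^*S_{ij}$. So $\Ker\Phi$ is generated by $\sigma_{ij}-E_{ij}$ for a unique $E_{ij}\in\tO\otimes\Sigma_{ij}$. We call $E=E(\varphi)=(E_{ij})_{i\neq j}$ the {\em defect} of $\varphi$ and grade it as in Definition \ref{d.Delta}. It does not depend on the choice of the $\xi_i$.
\end{definition}

\begin{lemma}\label{l.struct}
The coefficients of $E$ in the given bases of the $\Sigma_{ij}$ are the Taylor series of elements $y_s\in\widetilde{\sJ}$. The component of $E$ of weight $\mu$ is homogeneous of degree $\mu$ as a function of $(u,\tau,b)$. For each $l\geq1$,
\begin{equation}\label{e.E}
E^{(l)}=\Delta(b^{(l)})+P_l(u,\tau,b^{(1)},\dots,b^{(l-1)}),
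\end{equation}
where $P_l$ is a polynomial in $\tau,b$ with coefficients regular on $W$.
\end{lemma}

\begin{proof}
The recursion (\ref{e.rec}) can be carried out over $\widetilde{\sJ}$, with $D_i,\tau_i$ in place of $f_i,t_i$. Use the frame $\bar\xi=\tau_i\xi_i$, $\bar\eta_k=\tau_i^k\tau_j\eta_k$. Then
$$D_i\cdot\bar\xi=b_i[f_i]\,\bar\xi,\qquad D_i\cdot\bar\eta_k=(k\,b_i[f_i]+b_j[f_i])\,\bar\eta_k+\bar\eta_{k+1}.$$
The last term of (\ref{e.rec}) becomes $-b_i[\theta_k]\,\bar\xi$, and (\ref{e.serre}) becomes
$$\bar\eta_{m+1}=c\,\tau_i^m\tau_j\,\bar\xi+\sum_{k=0}^mc_k\tau_i^{m+1-k}\,\bar\eta_k.$$
The frame $\Phi(f_i),\Phi(\theta_0),\dots,\Phi(\theta_m)$ differs from this one by a unipotent triangular matrix. Hence the $y_s$ exist, are homogeneous of the required degrees, and involve no negative powers of $\tau$. In $\sO(W)[\tau,b]$, let $\fm$ be the ideal generated by the $\tau_i$ and all products of two coordinates $b_i[w]$. It is stable under the $D_j$, and modulo $\fm$ our recursion reduces to (\ref{e.delta}). So the coordinates of $E-\Delta(b)$ lie in $\fm$. An element of $\fm$ of height $l$ involves no coordinate of $b$ of height $\geq l$.
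\end{proof}

\begin{definition}
A free development is a {\em $k$-development}, for $0\leq k\leq\infty$, if all $t_i$ lie in $\bO$ and $E^{(l)}=0$ for all $l\leq k$.
\end{definition}

\begin{lemma}\label{l.desc}
If $\varphi$ is a $k$-development, then $(\varphi^*g)^{(l)}\in\bO$ for all $g$ and $l\leq k+1$, and $E^{(k+1)}\in M$. At a point $u$ as in Definition \ref{d.dev}, the $\infty$-developments are exactly the developments.
\end{lemma}

\begin{proof}
We must show that $\varphi^*g$ vanishes on $w\sigma_{ij}w'$ whenever $w,w'$ are words and the total length is at most $k+1$. The function $w'\varphi^*g$ is a sum of terms $h\,\varphi^*g'$ with $h\in\bO$. We have $\sigma_{ij}h=0$, and $\sigma_{ij}\varphi^*g'=E_{ij}\varphi^*g'$ because $\Phi$ lifts ${\rm d}\varphi$. The coefficients of $E_{ij}$ have no terms of height less than $k-m$, while $w$ has length at most $k-m-1$. This proves the first statement. The second follows, since the coefficients of $E$ lie in the ring generated by $\bO$ and $\varphi^*\sO_{U,u}$.

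The equation $E_{ij}=0$ means that $\Phi(\sigma_{ij})=0$. The $TU$-component of $\Phi(\sigma_{ij})$ vanishes when $\varphi^*$ takes values in $\bO$. By Proposition \ref{p.J} (3), the vanishing of its $J_{ij}$-component is (D2). This gives the last statement.
\end{proof}

\begin{lemma}\label{l.act}
The group $\exp(\ha_+)$ acts on the set of $k$-developments, preserving $u$, $\tau$ and $E^{(k+1)}$. If $s\in\ha_+$ has lowest term $s^{(l)}$, then $\exp(s)$ changes $b$ by $\beta(s^{(l)})$ plus terms of greater height.
\end{lemma}

\begin{proof}
The automorphism $\gamma=\exp(s)$ of $\bO$ satisfies $f_i\gamma(h)=\kappa_i\gamma(f_ih)$ for units $\kappa_i=1+\beta_i(s^{(l)})+\cdots$ of $\bO$. By Lemma \ref{l.free}, applied to $\sA=\tO$, it extends uniquely to an endomorphism $\gamma$ of $\tO$ fixing $o$ and satisfying the same equations. By (\ref{e.tri}), the operator $\gamma-1$ raises heights. In particular $\gamma$ is an automorphism. The homomorphism $\gamma\circ\varphi^*$ is the free development with units $\kappa_i\gamma(t_i)\in\bO$. This gives the assertion about $b$.

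For a derivation $x$ of $\tO$, write $x^{\gamma}=\gamma x\gamma^{-1}$. The module $\sT_{ij}$ is generated by $\tO f_i$ and by the brackets of $\tO f_j$ with at most $m+1$ elements of $\tO f_i$. So it is preserved by $x\mapsto x^{\gamma}$. Its submodule $\tO\sigma_{ij}$ consists of the elements that kill $\bO$, so it is preserved too. Thus $\sigma_{ij}^{\gamma}=\kappa\,\sigma_{ij}$ with $\kappa(o)=1$.

The map $\Phi$ depends only on $\varphi$ and the lines $\tO f_i$, $\tO f_j$. Indeed, its $J_{ij}$-component is the unique linear map that kills $\tO f_i$, equals ${\rm d}\varphi$ on $\tO f_j$, and carries $[x,\cdot\,]$ to $\nabla_x$ for $x\in\tO f_i$. Therefore the kernel of the map $\Phi$ of $\gamma\circ\varphi^*$ is generated by $(\sigma_{ij}-E_{ij})^{\gamma}$. The new defect is $\kappa^{-1}E_{ij}^{\gamma}$, which has the same lowest term as $E_{ij}$.
\end{proof}

\begin{remark}\label{r.Gamma}
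Let $\gamma$ be any continuous automorphism of $\bO$ preserving the lines $\bO f_i$. After composing with an element of $T$, the operator $\gamma-1$ raises heights by (\ref{e.tri}). Then $\log\gamma\in\ha_+$. So $\Gamma$ is the group of all such automorphisms.
\end{remark}

\section{Vanishing of the obstructions}\label{s.obs}

In this section we prove the formal part of Theorem \ref{t.main}.

\begin{theorem}\label{t.formal}
At every point $u$ as in Definition \ref{d.dev}, developments exist, and $\Gamma$ acts simply transitively on them.
\end{theorem}

\begin{notation}
Let $\sJ$ be the quotient of $\widetilde{\sJ}$ by the conditions $b_i\in\bO$. The derivations $D_j$ descend to it. Let $\sJ_k\subset\sJ$ be generated over $\sO(W)[\tau^{\pm1}]$ by the coordinates of $b$ of height at most $k$. By (\ref{e.E}), the coordinates $D_wy_s$ of $E^{(1)},\dots,E^{(k)}$ lie in $\sJ_k$. Let $\sI_k\subset\sJ_k$ be the ideal they generate, and put $\sG_k={\rm Spec}(\sJ_k/\sI_k)$. Then $\sG_0=W\times T$ and $D_j\sI_{k-1}\subset\sI_k$.
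\end{notation}

\begin{proposition}\label{p.tower}
For every $k\geq1$, the map $\sG_k\to\sG_{k-1}$ is a trivial bundle of affine spaces with fiber $(\Ker\Delta)^{(k)}$.
\end{proposition}

\begin{proof}
Let $k\geq0$ and assume the statement up to $k$, for all choices in Setup \ref{setup}. In particular $\sG_0,\dots,\sG_k$ are smooth. By (\ref{e.E}) and Lemma \ref{l.desc}, the function $P_{k+1}$ on $\sG_k$ takes values in $M^{(k+1)}$. Its class is a morphism
$${\rm ob}:\sG_k\longrightarrow(\Coker\Delta)^{(k+1)}.$$
Its value at a point is the class of $E^{(k+1)}$ for any $k$-development over that point. By (\ref{e.E}), it suffices to prove that ${\rm ob}=0$.

{\em Step 1: ${\rm ob}$ depends only on $(u,\tau)$.} Take two $k$-developments $(u,\tau,b)$ and $(u,\tau,b')$. If $b$ and $b'$ first differ in height $l\leq k$, then the difference in that height lies in $\Ker\Delta=\beta(\fa)$, by (\ref{e.E}) and Theorem \ref{t.lin}. By Lemma \ref{l.act}, we can remove it without changing $E^{(k+1)}$. After at most $k$ steps, the two points of $\sG_k$ coincide. Since $\sG_k\to\sG_0$ has a section, ${\rm ob}$ is a regular function on $\sG_0$.

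{\em Step 2: these functions glue.} Identify $\sG_0$ with the bundle of tuples of nonzero vectors of the $F_i$ over $W$, by $(u,\tau)\mapsto(\tau_i\xi_i(u))=({\rm d}_o\varphi(f_i))$. Let $\xi_i'=h_i\xi_i$ be other generators and $\varphi$ a $k$-development for the $\xi_i$. For the $\xi_i'$, the same map $\varphi$ has units $t_i/\varphi^*h_i$. By Lemma \ref{l.desc}, their terms of height at most $k+1$ lie in $\bO$. Discard the higher terms. By (\ref{e.E}), we obtain a $k$-development for the $\xi_i'$ with the same $E^{(k+1)}$ and the same vectors ${\rm d}_o\varphi(f_i)$. So ${\rm ob}$ does not depend on the generators. By the homogeneity in Lemma \ref{l.struct}, its component of weight $\mu=\sum\mu_j\alpha_j$ is a section
$${\rm ob}_{\mu}\in H^0\Bigl(U^o,\bigotimes_jF_j^{-\mu_j}\Bigr)\otimes(\Coker\Delta)_{\mu}.$$

{\em Step 3: the values of ${\rm ob}$ are $\fn$-invariant.} For $k=0$ this holds because $M^{(0)}=0$. Let $k\geq1$ and let $\lambda$ be a linear form on $M^{(k)}$ that vanishes on the image of $\Delta$. Write $\lambda(\sum h_s\otimes s)=\sum h_s(w_s)$ with $w_s\in\rU\ff$ of the appropriate lengths, and put $y=\sum D_{w_s}y_s=\lambda(E^{(k)})$. By (\ref{e.E}) we have $y\in\sJ_{k-1}$. It vanishes on $\sG_k$, which surjects onto the reduced scheme $\sG_{k-1}$. So $y\in\sI_{k-1}$ and $D_iy\in\sI_k$. At a $k$-development this gives
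$$0=D_iy=\sum_sD_{f_iw_s}y_s=-\lambda\bigl(R_{f_i}E^{(k+1)}\bigr).$$
Hence $R_{f_i}E^{(k+1)}$ lies in the image of $\Delta$ for every $i$.

{\em Step 4: conclusion.} If $\mu$ is antidominant, then ${\rm ob}_{\mu}=0$ by Step 3 and Theorem \ref{t.lin}. Otherwise $\mu(\alpha_i^{\vee})>0$ for some $i$. A general fiber $C_i$ is contained in $U^o$, and the line bundle in Step 2 has degree $-\sum_ja_{ij}\mu_j=-\mu(\alpha_i^{\vee})<0$ on it. So ${\rm ob}_{\mu}=0$ in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.formal}]
By Proposition \ref{p.tower}, there is an $\infty$-development at $u$. It is a development by Lemma \ref{l.desc}. Given two developments, use $T$ to make their $\tau$ equal. Then repeat Step 1 in all heights. The resulting product converges in $\exp(\ha_+)$ and carries one development to the other. The action is free, because $T$ acts freely on $\tau$ and $\beta$ is injective on $\ha_+$.
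\end{proof}

\section{Rationality and the deck algebra}\label{s.rat}

Fix a development $\varphi$ at $u$.

\begin{proposition}\label{p.rat}
The development $\varphi$ is the germ of a rational map $G/B\dashrightarrow U$ regular at $o$. If a Schubert variety is a union of lines of type $i$, then a general one of these lines is mapped isomorphically onto a fiber of $\pi_i$.
\end{proposition}

\begin{proof}
Let $\sA\subset\bO$ be the smallest subring that contains $\varphi^*\sO_{U,u}$, is stable under all $f_j$, and contains the inverse of each of its elements that does not vanish at $o$. By (D1), it contains the $t_j$. Fix $i$ and let $\sA_i\subset\sA$ be the subring of elements killed by a power of $f_i$. By the Serre relations, $\sA_i$ is stable under all $f_j$. Hence so is its localization $\sA_i'$ at $o$.

Choose $j$ with $m=m_{ij}>0$, and a local basis $s_0,\dots,s_m$ of $\pi_{i*}F_j^{\vee}$ with $s_0(u)\neq0$. These sections embed the nearby fibers of $\pi_i$, so $\sO_{U,u}$ is a localization of the algebra generated over $\sO_{U_i,\pi_i(u)}$ by the $s_l/s_0$. Functions pulled back from $U_i$ are killed by $f_i$. By (D2), the functions $t_j\varphi^*(s_l(\xi_j))$ lie in $\sA_i$. Therefore $\varphi^*\sO_{U,u}\subset\sA_i'$, and $\sA=\sA_i'$.

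Thus $\exp(zf_i)$ sends each element of $\sA$ to a quotient of two elements of $\sA[z]$, the denominator having invertible constant term. By induction on $r$, for $h\in\sA$ the series
\begin{equation}\label{e.BS}
h\bigl(\exp(z_1f_{i_1})\cdots\exp(z_rf_{i_r})\bigr)\in\C[[z_1,\dots,z_r]]
\end{equation}
is a rational function.

Let $(i_1,\dots,i_r)$ be a reduced word for $w$. The map $z\mapsto\exp(z_1f_{i_1})\cdots\exp(z_rf_{i_r})\cdot o$ is a chart of the Bott--Samelson resolution, so it is birational onto the Schubert variety $X_w$ (see Chapter VII of \cite{Ku}). The opposite big cell cuts out an affine neighborhood of $o$ in $X_w$. Its coordinate ring is generated by matrix coefficients of highest weight vectors, and so it is the image of $\Og$ in $\C[z]$. This ring is positively graded, so its completion at $o$ embeds in $\C[[z]]$. The series (\ref{e.BS}) lies both in this completion and in the function field of $X_w$. By faithful flatness, it lies in $\sO_{X_w,o}$. This proves the first statement.

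If $X_w$ is a union of lines of type $i$, we may take $i_r=i$. Fix general $z_1,\dots,z_{r-1}$. By (D1), the line with coordinate $z_r$ is mapped nonconstantly to a fiber of $\pi_i$. By (D2), the composition with the degree $m$ embedding $[s_0:\dots:s_m]$ is given by polynomials of degree at most $m$. So the map has degree 1.
\end{proof}

\begin{proposition}\label{p.deck}
Let $\fh=\{s\in\ha\mid s(\varphi^*g)=0\mbox{ for all }g\in\sO_{U,u}\}$. The projection $\ha\to\fn$ maps $\fh$ isomorphically onto the kernel of ${\rm d}_o\varphi:\fn\to T_uU$.
\end{proposition}

\begin{proof}
Clearly $\fh$ projects into this kernel. Let $s\in\ha$ be any element projecting into it, so that $(s\varphi^*g)(o)=0$ for all $g$. Put $v_i(s)=\beta_i(s)+s(t_i)/t_i$. Then
$$f_i(s\varphi^*g)=t_i\cdot s\varphi^*(\xi_ig)+v_i(s)\,t_i\,\varphi^*(\xi_ig).$$
By induction on the height, $s\in\fh$ if and only if $v(s)=0$.

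The element $v(s)$ is the variation of $(\log t_i)$ along a tangent vector at $\varphi$ which annihilates all the ideals $\sI_k$ and does not move $u$. Indeed, the component $R_x$ of $s$ gives the tangent vector $-D_x$, and the other components give tangent vectors to the $\Gamma$-orbit of $\varphi$. Differentiating (\ref{e.E}), we see that the lowest term of $v(s)$ lies in $\Ker\Delta=\beta(\fa)$; in height $0$ this is automatic. On the other hand, for $s'\in\fa$ of height $l\geq0$, the element $v(s')$ is $\beta(s')$ plus terms of greater height. Hence there is a unique $s'\in\ft\oplus\ha_+$, constructed height by height, with $v(s-s')=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Parts (1)--(3) follow from Theorem \ref{t.formal} and Propositions \ref{p.rat} and \ref{p.deck}. Assume the hypothesis of (4). The map ${\rm d}\varphi$ sends an iterated bracket of the $f_i$ to a unit times the same bracket of the $\xi_i$, plus a combination of shorter brackets. So ${\rm d}_o\varphi$ is surjective. Choose $x_1,\dots,x_n\in\fn$ mapping to a basis of $T_uU$. By Proposition \ref{p.deck},
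$$\ha=(\ft\oplus\ha_+)\oplus\langle R_{x_1},\dots,R_{x_n}\rangle\oplus\fh.$$
The first summand vanishes at $o$. By the Poincar\'e--Birkhoff--Witt theorem, an element $h\in\bO^{\fh}$ is therefore determined by the series
$$\bigl(\exp(z_1R_{x_1})\cdots\exp(z_nR_{x_n})\,h\bigr)(o).$$
By the inverse function theorem, the composition $\widehat{\sO}_{U,u}\to\bO^{\fh}\to\C[[z]]$ is an isomorphism. Hence $\varphi^*:\widehat{\sO}_{U,u}\to\bO^{\fh}$ is an isomorphism.

The closures of the images $\varphi(X_w)$ form a directed family of irreducible subvarieties, so one of them contains all the others. An element of $\bO$ vanishing on every $X_w$ is zero, and $\varphi^*$ is injective. So this largest member is $U$, and $\varphi$ is dominant.

Finally, let $\varphi'$ be a development of $(U',u')$, also satisfying the hypothesis of (4), with the same $A$ and $\fh$. We get an isomorphism $\widehat{\sO}_{U',u'}\cong\bO^{\fh}\cong\widehat{\sO}_{U,u}$, which preserves each $F_i$ by (D1). As before, let $Y\subset U\times U'$ be the largest of the closures of $(\varphi,\varphi')(X_w)$. Since $\varphi'$ factors formally through $\varphi$, the map $(\varphi,\varphi')$ has generic rank at most $n$ in each chart (\ref{e.BS}). So $\dim Y\leq n$. Thus each $g'\in\sO_{U',u'}$ satisfies on $Y$ a nontrivial polynomial equation with coefficients in $\sO_{U,u}$. Its image in $\widehat{\sO}_{U,u}$ satisfies the same equation. It is an algebraic power series, and hence converges.
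\end{proof}

\begin{example}
Let $U\subset\BP^2\times\BP^2$ be a smooth divisor of bidegree $(2,2)$, with its two projections. Then $F_1=\sO(-2,1)$ and $F_2=\sO(1,-2)$, so $a_{12}=a_{21}=-4$. As $a_{12}\neq0$, the distribution $F_1+F_2$ is not integrable. So all these threefolds are quotients of the flag variety of a single hyperbolic Kac--Moody group.
\end{example}

\section{Minimal rational curves whose VMRT's are homogeneous}\label{s.vmrt}

Recall that a {\em family of minimal rational curves} on $X$ is an irreducible component $\sK$ of the normalized space of rational curves whose members through a general point $x$ form a nonempty projective variety $\sK_x$. To apply Theorem \ref{t.main}, we pass to the bundle of complete flags of the VMRT's. For manifolds with smooth evaluation map, this idea appears in \cite{OSW}. Here the VMRT's may degenerate along a divisor that meets every member of $\sK$, and the main task is to extend the flags across it.

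\begin{notation}\label{n.Z}
Let $Z$ be as in Definition \ref{d.class} and $z\in Z$. Let $Z_k$ run over its factors, omitting the Veronese factor in class (II). The lines on $Z_k$ through the given point form a variety $\sB_k\subset\BP\sD_k$, where $\sD_k\subset T_zZ$ is its span. Since the simple root of $Z_k$ is long, $\sB_k$ is the closed orbit of the Levi factor of the isotropy group, and it is Hermitian symmetric under this group \cite{LM}. Hence this Levi factor is isogenous to $\Aut(\widehat{\sB}_k)^0\subset{\rm GL}(\sD_k)$.

As $Z$ is cut out by quadrics, the base locus of its second fundamental form is $\sB=\bigsqcup\sB_k$. Put $\sD=\bigoplus\sD_k$. Let $H=\prod\Aut(\widehat{\sB}_k)^0$ in class (I). In class (II), the quotient $T_zZ/\sD$ is the tangent space of the Veronese factor, and we let $H=\prod\Aut(\widehat{\sB}_k)^0\times{\rm GL}(T_zZ/\sD)$. In both cases $H$ is determined by $\sB\subset\BP T_zZ$, and it is isogenous to the reductive quotient of the stabilizer of $z$ in $L$. So the Borel subgroups of $H$ correspond to the Borel subgroups of $L$ fixing $z$.
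\end{notation}

\begin{setup}\label{setupX}
Let $(X,\sK)$ be as in Theorem \ref{t.vmrt}. By \cite{Ke} and \cite{HM04}, the tangent map $\sK_x\to\sC_x$ is the normalization for general $x$, so here it is an isomorphism. Choose a Zariski open subset $X^o\subset X$ of such points, over which the VMRT's form an \'etale locally trivial family. Let $\sK^o$ be the set of members meeting $X^o$, with universal $\BP^1$-bundle $q:\sU\to\sK^o$ and evaluation map $p:\sU\to X$. By Proposition 1.4 of \cite{Hw01}, the pull-back of $TX$ to each of these curves is
$$\sO(2)\oplus\sO(1)^{\oplus\dim Z}\oplus\sO^{\oplus(\dim X-1-\dim Z)}.$$
Consequently $p$ is a submersion, and the tangent map $\sU\to\BP TX$ is a morphism which is an immersion on every fiber of $p$. On the fibers of $q$, the bundle $\sV=\Ker({\rm d}p)$ is a sum of copies of $\sO(-1)$, and the normal bundle of this immersion is a sum of copies of $\sO(-2)$.
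\end{setup}

\begin{proposition}\label{p.flag}
There are a finite \'etale cover $X'\to X^o$ and a projective manifold $U$, birational to a bundle over $X'$ whose fiber is the complete flag variety of $L$, with the following rulings: one ruling $\pi_i$ for each simple root of $L$, and a ruling $\pi_0$ whose fibers lift the members of $\sK$. Their Cartan matrix extends that of $L$, has $a_{i0}=-\lambda_i$, and is indecomposable and symmetrizable.
\end{proposition}

\begin{proof}
As observed by Mok \cite{Mk}, the second fundamental form of the fibers of $p$ is a section of a bundle that is trivial on the fibers of $q$. So $\BP\sV$ and the base locus $\sB\subset\BP\sV$ are pulled back from $\sK^o$. Since every fiber of $q$ meets $p^{-1}(X^o)$, the pair $\sB\subset\BP\sV$ is locally trivial over all of $\sU$, with fiber as in Notation \ref{n.Z}. Let $Y\to\sU$ be the bundle of Borel subgroups of the groups $H$. It is the pull-back of a bundle $Y_0\to\sK^o$. For $x\in X^o$, the fiber of $Y$ over $x$ is the variety of Borel subgroups of $\Aut(\sC_x)^0$.

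The nodes of the Dynkin diagram of $\Aut(\sC_x)^0$ correspond to the nodes of $H$, the components of $\sB$, and, in class (II), one more node for the Veronese factor. So they form a local system of finite sets pulled back from $\sK^o$. Replace $\sK^o$ by a connected finite \'etale cover trivializing it, and pull back $\sU$, $Y$ and $Y_0$. Since $Z$ is simply connected, the induced cover of $p^{-1}(X^o)$ comes from a cover $X'\to X^o$.

Now each simple root of $L$ gives a $\BP^1$-fibration of $Y|_{X'}$, and $Y\to Y_0$ is one more. Take for $U$ a smooth projective model of $Y$ on which they all become rulings. Over $X'$, the bundle $F_0$ is the pull-back of the tautological line bundle of $\BP TX$, so $a_{i0}=-\lambda_i$. By Lemma \ref{l.GCM}, the node $0$ is joined to exactly one node of each component of the diagram of $L$. Hence the diagram of $A$ is a tree.
\end{proof}

\begin{proposition}\label{p.minus}
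In class {\rm (I)} we have $a_{0i}=a_{i0}$ for all $i$.
\end{proposition}

\begin{proof}
Only the node $i$ that defines a factor $Z_k$ needs to be considered. A point $y\in Y$ is a Borel subgroup of $H$, so it fixes a unique point of $\sB_k$. This gives a line subbundle $\ell$ of the pull-back of $\sV$ to $Y$, of degree $-1$ on the fibers of $Y\to Y_0$. Over $X'$, the bundle $F_i$ projects isomorphically onto $\ell$. It suffices to show that the inverse map $\ell\to TY$ is locally bounded on $Y$. For then it extends holomorphically and identifies $\ell$ with $F_i$ everywhere.

Near a point $z_0\in\sU$, choose a holomorphic trivialization of $\sD\subset\sV$ in which $\sB$ is constant, and let $\nabla'$ be the corresponding connection. Let $z$ be a nearby point over $x\in X^o$. Choose a parabolic subgroup of $\Aut(\sC_x)^0$ opposite to the stabilizer of $z$. Its unipotent radical acts simply transitively on a neighborhood of $z$ in $\sC_x$. Let $\nabla$ be the connection on $\sD$ there for which the invariant vector fields are parallel. At a point $y$ over $z$, the line $F_i$ is the $\nabla$-horizontal lift of $\ell$. Put $\Psi=(\nabla-\nabla')_z\in\Hom(\sD_z,{\rm Lie}\,H)$.

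Let $v\in\widehat{\sB}_k$, and let $w$ lie in $T_v\widehat{\sB}_k$ or in $\sD_l$ with $l\neq k$. The corresponding invariant vector fields commute. In the first case, this is because $2\alpha_i+\beta$ is not a root for any root $\beta$ of the Levi factor, $\alpha_i$ being long. Hence $\Psi(v)w-\Psi(w)v$ is, up to sign, the torsion of $\nabla'$. Also, the integral curves of $v$ are sent to lines by the tangent map, which is a fiberwise immersion near $z_0$. So $\Psi(v)v\wedge v$ is determined by the 2-jet of that map. Thus both expressions stay bounded as $z\to z_0$. They depend linearly on $\Psi$, so $\Psi$ is the sum of a bounded term and a term $\Psi_0$ for which both vanish.

For $w\in\sD_l$ we get $\Psi_0(v)w=\Psi_0(w)v\in\sD_l\cap\sD_k=0$. Next, differentiating $\Psi_0(v)v=c(v)v$ in a direction $w\in T_v\widehat{\sB}_k$ gives $\Psi_0(v)w\equiv\frac12c(v)w$ modulo $v$. So $\Psi_0(v)$ fixes $[v]$, acts as a scalar on $T_{[v]}\sB_k$, and acts trivially on the other $\sD_l$. It therefore lies in the solvable radical of the stabilizer of $[v]$ in ${\rm Lie}\,H$, and hence in every Borel subalgebra fixing $[v]$. Thus $\Psi_0$ does not affect the horizontal lift of $\ell$, which is therefore bounded.
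\end{proof}

We can now prove our main application.

\begin{proof}[Proof of Theorem \ref{t.vmrt}]
Apply Theorem \ref{t.main} to the manifold $U$ of Proposition \ref{p.flag}, at a general point $u$ over $x$. Let $\psi$ be the composition of $\varphi$ with the projection to $X$. By (D1), $\psi^*$ takes values in $\bO_P=\bigcap_{i\neq0}\Ker f_i$, the ring of formal functions on $G/P$. The proof of Proposition \ref{p.rat}, applied to minimal coset representatives $w$, shows that $\psi$ is rational on the Schubert varieties of $G/P$ and regular at $o$. By the same proposition, general lines of type $0$ go to members of $\sK$.

In the grading of $\fg$ by the node $0$, the part $\fg_{-1}$ is the irreducible module over $\fl={\rm Lie}\,L$ with highest weight vector $f_0$, of weight $\sum\lambda_i\omega_i$. So $\fg_{-1}\cong V$, and the orbit of $[f_0]$ is $Z$. The $F_i$ with $i\neq0$ generate the tangent bundle of the fiber of $U$ over $x$. Hence $\varphi$ maps the formal group of $\fn\cap\fl$ submersively to that fiber. For $n$ in this group, (D1) shows that ${\rm d}_o\psi({\rm Ad}(n)f_0)$ spans the point of $\sC_x$ underlying $\varphi(n)$. Thus ${\rm d}_o\psi$ maps $\widehat Z$ dominantly to $\widehat{\sC}_x$. Their linear spans have equal dimensions, so this map is an isomorphism. This proves (1).

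Under the hypothesis of (2), the $F_i$ generate $TU$ at a general point. Indeed, the foliation they generate contains the fibers over $X'$, so it descends to a foliation containing the VMRT's. The algebra $\ha$ preserves $\bO_P$. A formal function on $U$ killed by all $\xi_i$ with $i\neq0$ comes from $X$. So Theorem \ref{t.main} (4) shows that $\psi$ is dominant and
$$\psi^*\widehat{\sO}_{X,x}=(\bO_P)^{\fh}.$$
The germ of $(U,(F_i))$ determines the germ of $X$ as the leaf space of the $F_i$ with $i\neq0$. Through $F_0$, it also determines an open part of each nearby VMRT, and hence the whole VMRT by irreducibility. This proves (2).

If $X$ has Picard number 1, the hypothesis of (2) holds (see Section 2 of \cite{Hw01}). If $Z$ is not linear, its Gauss map is finite. The Cartan--Fubini theorem of \cite{HM01} then says that a local biholomorphism preserving the VMRT's between two such manifolds extends to a biregular map. This proves (3). The last assertion is Proposition \ref{p.minus}.
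\end{proof}

\begin{example}\label{e.Gr}
Let $Z$ be a rational normal curve of degree $d\geq2$. Then $Y=\sU$ and $F_1=\sV$, so
$$A=\begin{pmatrix}2&-1\\-d&2\end{pmatrix}.$$
For $d=3$ and $\dim X=4$, the case left open in \cite{HL}, the VMRT structure is thus the quotient of the adjoint variety of $G_2$ by one vector field. The matrix is affine for $d=4$ and hyperbolic for $d\geq5$.

Every $d$ occurs on a Fano manifold of Picard number 1. Indeed, let $X$ be a general linear section of codimension $d-1$ of ${\rm Gr}(2,d+2)$. Its lines through a general point form a smooth linear section of codimension $d-1$ of the Segre variety $\BP^1\times\BP^{d-1}$, which is a rational normal curve of degree $d$. For $d\geq5$, each of these manifolds is therefore a quotient of a hyperbolic Kac--Moody flag variety, and is determined by its deck algebra.
\end{example}

\begin{thebibliography}{OSWW}

\bibitem[BL]{BL} Beauville, A. and Laszlo, Y.: Conformal blocks and generalized theta functions. Comm. Math. Phys. {\bf 164} (1994) 385-419

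\bibitem[CS]{CS} Cahen, M. and Schwachh\"ofer, L.: Special symplectic connections. J. Differential Geom. {\bf 83} (2009) 229-271

\bibitem[CN]{CN} \v{C}ap, A. and Neusser, K.: Geometry of conic connections. arXiv:2607.03604

\bibitem[DS]{DS} Drinfeld, V. and Simpson, C.: $B$-structures on $G$-bundles and local triviality. Math. Res. Lett. {\bf 2} (1995) 823-829

\bibitem[FGT]{FGT} Fishel, S., Grojnowski, I. and Teleman, C.: The strong Macdonald conjecture and Hodge theory on the loop Grassmannian. Annals Math. {\bf 168} (2008) 175-220

\bibitem[GL]{GL} Garland, H. and Lepowsky, J.: Lie algebra homology and the Macdonald--Kac formulas. Invent. math. {\bf 34} (1976) 37-76

\bibitem[GS]{GS} Grojnowski, I. and Shepherd-Barron, N. I.: Recognizing flag varieties and reductive groups. arXiv:2509.03504

\bibitem[HH]{HH} Hong, J. and Hwang, J.-M.: Characterization of the rational homogeneous space associated to a long simple root by its variety of minimal rational tangents. Adv. Stud. Pure Math. {\bf 50} (2008) 217-236

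\bibitem[Hw01]{Hw01} Hwang, J.-M.: Geometry of minimal rational curves on Fano manifolds. ICTP Lect. Notes {\bf 6} (2001) 335-393

\bibitem[Hw10]{Hw10} Hwang, J.-M.: Equivalence problem for minimal rational curves with isotrivial varieties of minimal rational tangents. Ann. scient. Ec. Norm. Sup. {\bf 43} (2010) 607-620

\bibitem[HL]{HL} Hwang, J.-M. and Li, Q.: Minimal rational curves and 1-flat irreducible G-structures. J. Geom. Anal. {\bf 32} (2022)

\bibitem[HL24]{HL24} Hwang, J.-M. and Li, Q.: Characteristic conic connections and torsion-free principal connections. J. Math. Pures Appl. (2024)

\bibitem[HM01]{HM01} Hwang, J.-M. and Mok, N.: Cartan--Fubini type extension of holomorphic maps for Fano manifolds of Picard number 1. J. Math. Pures Appl. {\bf 80} (2001) 563-575

\bibitem[HM04]{HM04} Hwang, J.-M. and Mok, N.: Birationality of the tangent map for minimal rational curves. Asian J. Math. {\bf 8} (2004) 51-63

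\bibitem[Kac]{Kac} Kac, V.: {\em Infinite dimensional Lie algebras}. Third edition. Cambridge University Press, 1990

\bibitem[Ke]{Ke} Kebekus, S.: Families of singular rational curves. J. Alg. Geom. {\bf 11} (2002) 245-256

\bibitem[Ku]{Ku} Kumar, S.: {\em Kac--Moody groups, their flag varieties and representation theory}. Progress in Math. {\bf 204}, Birkh\"auser, 2002

\bibitem[LM]{LM} Landsberg, J. M. and Manivel, L.: On the projective geometry of rational homogeneous varieties. Comm. Math. Helv. {\bf 78} (2003) 65-100

\bibitem[Liu]{Liu} Liu, Y.: On isotrivial cone structures of highest weight type. arXiv:2607.29140

\bibitem[MS]{MS} Merkulov, S. and Schwachh\"ofer, L.: Classification of irreducible holonomies of torsion-free affine connections. Annals Math. {\bf 150} (1999) 77-149

\bibitem[Mk]{Mk} Mok, N.: Recognizing certain rational homogeneous manifolds of Picard number 1 from their varieties of minimal rational tangents. AMS/IP Stud. Adv. Math. {\bf 42} (2008) 41-61

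\bibitem[OSWW]{OSWW} Occhetta, G., Sol\'a Conde, L. E., Watanabe, K. and Wi\'sniewski, J. A.: Fano manifolds whose elementary contractions are smooth $\BP^1$-fibrations: a geometric characterization of flag varieties. arXiv:1407.3658

\bibitem[OSW]{OSW} Occhetta, G., Sol\'a Conde, L. E. and Wi\'sniewski, J. A.: Flag bundles on Fano manifolds. arXiv:1601.07299

\bibitem[Sl]{Sl} Slofstra, W.: A Brylinski filtration for affine Kac--Moody algebras. arXiv:1012.2095

\bibitem[Te]{Te} Teleman, C.: Lie algebra cohomology and the fusion rules. Comm. Math. Phys. {\bf 173} (1995) 265-311

\end{thebibliography}
\end{document}
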